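\documentclass[reqno]{amsart}
\usepackage{geometry, amsmath, amssymb, amsthm, mathtools, hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{summary}[maintheorem]{Summary}
\newtheorem{introremark}[maintheorem]{Remark}

\newcommand{\Sph}{\mathbb{S}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\SWF}{\mathrm{SWF}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
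\newcommand{\cS}{\mathcal{S}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\res}{\mathrm{res}}
\DeclareMathOperator{\grad}{grad}

\title{On the stable homotopy types realized by Seiberg--Witten theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every map from the sphere spectrum to a finite spectrum can be realized in the Seiberg--Witten Floer spectrum of a rational homology $3$-sphere. As a consequence, at each prime, every indecomposable finite spectrum is a wedge summand of a Floer spectrum, up to suspension. Moreover, the Fr{\o}yshov invariant defined by any one Morava $K$-theory can be nonzero while those defined by all the others, and by ordinary cohomology, vanish.

The main tool is a Bauer--Furuta construction for families in which the spin$^c$ structure jumps across walls. It transfers the homotopy theory of weighted hyperplane arrangements to Floer spectra.
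\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $W$ be a compact spin$^c$ $4$-manifold with $b_1(W)=0$, bounded by a rational homology sphere $(Y,\fs)$, and let $\T$ denote the circle group. In~\cite{Man03}, Manolescu constructed a finite $\T$-spectrum $\SWF(Y,\fs)$, whose geometric fixed point spectrum is the sphere spectrum $\Sph$, together with a $\T$-map
\begin{equation}\label{eq:BF}
 S^{\iota\CC}\longrightarrow \Sigma^{b^+(W)}\SWF(Y,\fs),\qquad \iota=\tfrac18\bigl(c_1^2-\sigma(W)\bigr);
\end{equation}
see also~\cite{Kha15}. For $Y=S^3$ this is the Bauer--Furuta invariant~\cite{BF04} of a closed manifold. The Borel homology of $\SWF(Y,\fs)$ is monopole Floer homology~\cite{LM18}.

A basic question about these invariants is how much of stable homotopy theory they reach. The examples computed so far reach little of it. To our knowledge, the only nonzero classes of positive degree that have been found as non-equivariant invariants of closed manifolds with $b_1=0$ are $\eta$, $\eta^2$ and $\eta^3$~\cite{Bau04}. The most extensive computation of Floer spectra is that of Dai--Sasahira--Stoffregen~\cite{DSS}, for almost rational plumbed manifolds; see~\cite{BH26} for further Seifert manifolds. The $\T$-spectra of~\cite{DSS} are unions of representation spheres along linear subspheres, and they are determined by their Borel homology.

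The purpose of this paper is to show that these examples are not typical. We prove the following realization theorem, in which $(-)^\T$ denotes geometric fixed points.

\begin{maintheorem}\label{thm:main}
Let $G$ be a finite spectrum and let $\varphi\colon\Sph\to G$ be any map. There exist a spin$^c$ rational homology $3$-sphere $(Y,\fs)$ and $\T$-maps
\[
 \Sph\xrightarrow{\ \alpha\ }\SWF(Y,\fs)\xrightarrow{\ \beta\ }G
\]
such that $\alpha^\T=\id$, $\beta^\T=\varphi$, and the non-equivariant map underlying $\alpha$ factors through $\varphi$.
\end{maintheorem}

To state the consequences, let $E$ be ordinary cohomology with field coefficients or a Morava $K$-theory $K(p,h)$, where $p$ is a prime and $1\le h<\infty$. Each such $E$ defines a Fr{\o}yshov invariant $\delta_E(Y,\fs)\in\Q$ (Definition~\ref{dfn:delta}), which bounds $\iota$ for negative definite $W$.

\begin{summary}\label{sum}
The following statements hold.
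\begin{enumerate}
\item Let $G_1$ be any indecomposable wedge summand of the $p$-completion of a finite spectrum. For some $(Y,\fs)$, a suspension of $G_1$ is a wedge summand of the $p$-completion of the non-equivariant spectrum $\SWF(Y,\fs)$. In particular, every nonzero Steenrod operation acts nontrivially on the cohomology of some Floer spectrum.
\item For every $p$ and $1\le h<\infty$, there is $(Y,\fs)$ with $\delta_{K(p,h)}(Y,\fs)\ge1$ and with $\delta_E(Y,\fs)=0$ for every other $E$.
\item For every nonzero $\theta\in\pi_k\Sph$ with $k>0$, there are $(Y,\fs)$ with all $\delta_E(Y,\fs)=0$ and a $\T$-map $\alpha\colon\Sph\to\SWF(Y,\fs)$ with $\alpha^\T=\id$, whose underlying class has annihilator $(\theta)\subset\pi_*\Sph$. This $(Y,\fs)$ bounds no spin$^c$ rational homology ball.
\end{enumerate}
In each case the conclusion holds for the entire spin$^c$ rational homology cobordism class of $(Y,\fs)$, and $Y$ can be taken to be hyperbolic.
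\end{summary}

Our starting point is the view of the Bauer--Furuta map developed by Maegawa~\cite{Mae24}. There the map belongs to a family of Fredholm maps over an arbitrary base, and it is determined near the zero set. Nothing requires the family to come from a bundle of spin$^c$ manifolds. We construct a family on a fixed $4$-manifold, parameterized by a box in Euclidean space, in which the spin$^c$ structure changes by the class of an embedded sphere whenever the parameter crosses a wall. The index of the Dirac operator is then a sum of functions of one coordinate each. Spheres of square zero confine the solutions to a neighborhood of a prescribed affine subspace. On this subspace the index becomes the weight function of a hyperplane arrangement, and such functions can separate arbitrary polyhedra in a sphere.

Several ingredients come from earlier work. The use of spaces filtered by the Dirac index goes back to N\'emethi's lattice cohomology~\cite{Nem08}, and our paths of spin$^c$ structures are instances of his computation sequences~\cite{Nem05}. A single such path is turned into a map of spectra in~\cite{DSS}. To cross many walls at once, we adapt Bauer's method of permuting necks~\cite{Bau04}. Families of metrics stretched along configurations of surfaces appear in~\cite{Fro04,Kon16}. The invariants $\delta_E$ follow the pattern of~\cite{Fro10,Man16}; see~\cite{Man18} for the use of generalized cohomology in this setting. Since our manifolds have boundary, we pass to spectra by the Conley index and not by the six functors of~\cite{Mae24}.

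We would like to be clear about the scope of the result. Our manifolds are rational homology spheres, and we do not know whether integral ones suffice. We produce summands of $\SWF(Y,\fs)$ without computing the whole spectrum. The maps $\alpha$ and $\beta$ come from families, and not from single spin$^c$ manifolds.

\begin{introremark}
The non-equivariant invariants of closed manifolds are nilpotent in positive degree, a phenomenon discussed in~\cite{Mae24} as an obstacle to the $\frac{11}{8}$-conjecture. Summary~\ref{sum}(2) shows that the relative theory carries independent information at every chromatic height. We make no claim about closed manifolds or about the $\frac{11}{8}$-conjecture.
\end{introremark}

\subsection{Notations}
Manifolds are smooth and oriented. We work in the Spanier--Whitehead category of finite semifree $\T$-complexes, in which suspension by $\RR$ and by $\CC$ is inverted. Ordinary spectra are given the trivial action. In general $\SWF(Y,\fs)$ involves a formal suspension by a rational multiple of $\CC$, but this multiple is an integer in our examples. Duals are denoted by $D$. We use the equivalence $\SWF(-Y,\fs)\simeq D\,\SWF(Y,\fs)$ of~\cite{Man07}.

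Surfaces are identified with their Poincar\'e duals. A spin$^c$ structure on a simply connected $4$-manifold is identified with its characteristic class $K$, and we put $\iota(K)=(K^2-\sigma)/8$. On Euclidean spaces, $|\cdot|$ is the maximum norm. For the Seiberg--Witten equations we follow the conventions of~\cite{KM07}.

\section{Hyperplane arrangements and stable maps}

\subsection{From arrangements to Floer spectra}
Write $\RR^n=\RR^{n_+}\times\RR^{n_-}$ and $z=(z_+,z_-)$.

\begin{definition}
An \emph{arrangement} is a nonempty list of affine functions $\ell_1,\dots,\ell_r$ on $\RR^n$ with rational coefficients, together with signs $\epsilon_1,\dots,\epsilon_r$. Repetitions are allowed, and we scale the functions so that $|\ell_j|\le\frac14$ on $[-1,1]^n$. Its \emph{weight} is the function
\[
 \mu(z)=\#\{j\mid \epsilon_j=1,\ \ell_j(z)>0\}-\#\{j\mid \epsilon_j=-1,\ \ell_j(z)\ge0\}.
\]
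The \emph{opposite} arrangement is obtained by reversing all the signs $\epsilon_j$ and exchanging the roles of $z_+$ and $z_-$.
\end{definition}

\begin{definition}
A \emph{cycle} is a finite CW pair $(B,\partial B)$ with a map $\zeta=(\zeta_+,\zeta_-)\colon B\to[-\frac14,\frac14]^n$ such that $\zeta_+\neq0$ on $\partial B$, and such that $\mu\ge0$ on $\zeta(B)$ and on the \emph{rays}
\[
 \{(t\,\zeta_+(b),\zeta_-(b))\mid t\ge1\},\qquad b\in\partial B.
\]
The map of pairs $\zeta_+\colon(B,\partial B)\to(\RR^{n_+},\RR^{n_+}-0)$ defines its \emph{degree} $\deg\zeta\colon B/\partial B\to S^{n_+}$. A subcomplex $B_1\supset\partial B$ is \emph{heavy} if $\mu\ge1$ on $\zeta(B_1)$ and on the rays.
\end{definition}

The following theorem is proved in Sections~\ref{sec:mfd} and~\ref{sec:walls}.

\begin{theorem}\label{thm:cycles}
Let $(B,\partial B,\zeta)$ be a cycle for an arrangement, and let $(B',\partial B',\zeta')$ be a cycle for the opposite arrangement. There exist a spin$^c$ rational homology sphere $(Y,\fs)$ and $\T$-maps
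\[
 B/\partial B\longrightarrow\Sigma^{n_+}\SWF(Y,\fs),\qquad B'/\partial B'\longrightarrow\Sigma^{n_-}\SWF(-Y,\fs)
\]
which induce $\deg\zeta$ and $\deg\zeta'$ on fixed points. If a heavy subcomplex $B_1\subset B$ is given, the first map can be chosen to factor non-equivariantly through $B/B_1$.
\end{theorem}

\subsection{Realization of a stable map}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For large $n_+$, the map $\Sigma^{n_+-1}\varphi$ is represented by the inclusion of a triangulated $(n_+-1)$-sphere $S_+$ as a full subcomplex of a finite simplicial complex $P$. Then $P$ lies in the join of $S_+$ with a simplex. Hence it is a proper subcomplex of $S=S_+*S_-$, where $S_-$ is the boundary of a simplex of large dimension $n_-$. Identify $S$ with the round sphere of radius $\frac14$ in $\RR^{n_+}\times\RR^{n_-}$, so that $S_\pm$ become the coordinate spheres. Let $P'$ be a finite complex onto which $S-P$ deformation retracts.

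Let $B$ and $B'$ be the cones on $P$ and $P'$ with vertex $0$, and let $\zeta$ and $\zeta'$ be their inclusions. Put
\[
 \partial B=S_+,\qquad B_1=P,\qquad \partial B'=P'.
\]
The map $\deg\zeta$ is an equivalence, and it identifies $B/\partial B\to B/B_1$ with $\Sigma^{n_+}\varphi$. The map $\deg\zeta'$ is the suspension of $P'\to S-S_+\simeq S_-$. By Spanier--Whitehead duality for complements in a sphere, it is $\Sigma^{n_-}D\varphi\colon\Sigma^{n_-}DG\to S^{n_-}$.

It remains to choose the arrangement. For $e\in S$ and small $\eta>0$, consider the half-space $\{z\mid\langle z,e\rangle>(1-\eta)\langle e,e\rangle\}$. Its closure meets the ball bounded by $S$ in a small neighborhood of $e$. By compactness, and after small rational perturbations, we obtain three finite families of open half-spaces.
\begin{itemize}
\item The family $\mathcal F_1$ covers $P$, and the closures of its members miss $B'$.
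\item The family $\mathcal F_2$ covers $P'$ and the rays of $\zeta'$, and the closures miss $B$. Here we take $e\in P'$. Since $e_-\ne0$, we have $\langle z_-,e_-\rangle>0$ for $z$ near $e$, so the ray from such a $z$ stays in the half-space.
\item The family $\mathcal F_3$ covers $S_+$ and the rays of $\zeta$, and the closures miss $B'$ and the rays of $\zeta'$. Here we take $e\in S_+$ and keep the half-spaces independent of $z_-$.
\end{itemize}
Write each member as $\{\ell>0\}$. List the members of $\mathcal F_1$ once with sign $+$, those of $\mathcal F_2$ with sign $-$ and multiplicity $\#\mathcal F_1$, and those of $\mathcal F_3$ with sign $+$ and multiplicity $\#\mathcal F_1\cdot\#\mathcal F_2+1$. Then $\zeta$ is a cycle, $B_1$ is heavy, and $\zeta'$ is a cycle for the opposite arrangement.

The first map of Theorem~\ref{thm:cycles} now desuspends to $\alpha$. The second desuspends to a map $DG\to\SWF(-Y,\fs)$, whose dual is $\beta$, up to sign.
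\end{proof}

\subsection{Some consequences}
Let $E$ be as in the introduction. Its coefficient ring $E^*$ is a graded field, and $E^*(B\T)=E^*[[U]]$, where $U$ is the Euler class of $\CC$. We write $E_\T^*$ for reduced Borel cohomology. Restriction to fixed points becomes an isomorphism once $U$ is inverted.

\begin{definition}\label{dfn:delta}
Choose $c\in\Q$ so that $X=\Sigma^{-c\CC}\SWF(Y,\fs)$ involves no fractional suspension. The image of $E_\T^*(X)\to U^{-1}E^*_\T(X^\T)=E^*((U))$ is generated by a power $U^d$. We put $\delta_E(Y,\fs)=c+d$.
\end{definition}

When $b^+(W)=0$, the map~\eqref{eq:BF} is an equivalence on fixed points, so that $\iota\le\delta_E(Y,\fs)$.

\begin{lemma}\label{lem:formal}
Let $\varphi$, $\alpha$ and $\beta$ be as in Theorem~\ref{thm:main}.
\begin{enumerate}
\item The map underlying $\beta\alpha$ agrees with $\varphi$ in mod $p$ homology, for every $p$.
\item If $E^*(\varphi)\ne0$, then $\delta_E(Y,\fs)=0$. If $E^*(\varphi)=0$, then $\delta_E(Y,\fs)\ge1$.
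\end{enumerate}
\end{lemma}
\begin{proof}
(1) The $\T$-maps $\beta\alpha$ and $\varphi$ agree on fixed points. Hence the two maps $H^*(G;\FF_p)[U]\to\FF_p[U]$ agree after $U$ is inverted, and so they are equal. Now set $U=0$.

(2) Put $X=\SWF(Y,\fs)$. The map $\alpha$ gives $\delta_E\ge0$. If $E^*(\varphi)\neq0$, some class pulled back by $\beta$ restricts to a unit, and $\delta_E=0$. Otherwise the fiber $\psi\colon G'\to\Sph$ of $\varphi$ satisfies $\psi^*(1)\ne0$. The composite $\alpha\psi$ is non-equivariantly null. By the cofiber sequence $\T_+\to S^0\to S^\CC$, it extends to a $\T$-map $G'\wedge S^\CC\to X$. If $q\in E^*((U))$ is the restriction of a class on $X$, it follows that $\psi^*(1)q$ lies in $U\cdot E^*(G')[[U]]$. Thus $U$ divides $q$.
\end{proof}

\begin{proof}[Proof of Summary~\ref{sum}]
(1) Let $G_1$ be a summand of $G^\wedge_p$, suspended so that its lowest nonzero mod $p$ homology is in degree $0$. By the Hurewicz theorem and the surjectivity of $\pi_0G\to\pi_0(G^\wedge_p)/p$, there is $\varphi\colon\Sph\to G$ whose Hurewicz image is a nonzero class $g\in H_0(G_1;\FF_p)$. Write the map underlying $\alpha$ as $j\varphi$. By Lemma~\ref{lem:formal}, $\beta j$ fixes $g$. Hence so does the composite
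\[
 u\colon G_1\to G_p^\wedge\xrightarrow{\,j\,}\SWF(Y,\fs)^\wedge_p\xrightarrow{\,\beta\,}G_p^\wedge\to G_1.
\]
The ring $[G_1,G_1]$ is a finite $\Z_p$-algebra without nontrivial idempotents. It is therefore local, and its non-units are nilpotent modulo $p$. Thus $u$ is an equivalence. A nonzero Steenrod operation acts nontrivially on some finite spectrum, and hence on some $G_1$.

(2) By~\cite{Mit85,Rav84}, there is a finite $p$-torsion spectrum $G_h$ such that $K(p,i)^*G_h\ne0$ exactly for $i\ge h$. For a finite spectrum $M$, the unit $\Sph\to M\wedge DM$ and the evaluation $M\wedge DM\to\Sph$ are nonzero in $E$-cohomology exactly when $E^*M\neq0$. Let $\varphi$ have two components: the unit for $G_{h+1}$, and the map to the cofiber of the evaluation for $G_h$. Then $E^*(\varphi)=0$ exactly when $E^*G_{h+1}=0$ and $E^*G_h\neq0$, that is, when $E=K(p,h)$. Apply Lemma~\ref{lem:formal}.

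(3) Let $\varphi$ be the inclusion of the bottom cell into the cone of $\theta$. Its annihilator is $(\theta)$, and it is nonzero in every $E$. Lemma~\ref{lem:formal} shows that all $\delta_E$ vanish, and that the map underlying $\beta\alpha$ is $\varphi\in\pi_0G=\Z$. Thus the underlying class of $\alpha$ and the class $\varphi$ factor through each other, and they have the same annihilator. A rational homology ball would give a $\T$-map $\SWF(Y,\fs)\to\Sph$ of degree one on fixed points. Its composite with $\alpha$ would have underlying degree one, as in Lemma~\ref{lem:formal}(1), which forces $\theta=0$.

Finally, a spin$^c$ rational homology cobordism induces $\T$-maps in both directions which are equivalences on fixed points~\cite{Kha15,Man16}. So the conclusion of Theorem~\ref{thm:main} depends only on the cobordism class. Every class contains a hyperbolic manifold~\cite{Mye83}.
\end{proof}

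\section{The four-manifolds}\label{sec:mfd}

Throughout, $m\ge8$ is an integer divisible by $4$. It will eventually be large.

\subsection{Stars}

\begin{definition}
A \emph{profile} is a function $w\colon\Z\to\Z$ with $w(0)=0$, together with a finite list of \emph{kinks} $(\epsilon,t_0)\in\{\pm1\}\times\Z/m$. We require that the slope $w'(t)=w(t+1)-w(t)$ satisfy
\[
 w'(t)-w'(t-1)=\sum_{t_0\equiv t}\epsilon.
\]
The profile $-w$ has the kinks $(-\epsilon,t_0)$. We use only the following two profiles and their negatives.
\begin{itemize}
\item The \emph{step} is $m$-periodic, equal to $0$ for $-\frac m2<t\le0$ and to $1$ for $0<t\le\frac m2$. Its kinks are $(+,0)$, $(-,1)$, $(-,\frac m2)$, $(+,\frac m2+1)$.
\item The \emph{well} has $w'(t)=\lfloor\frac tm+\frac12\rfloor$. Its kinks are $(+,\frac m2)$, $(+,\frac m2)$, $(-,\frac m2)$. It is nonnegative, vanishes for $|t|\le\frac m2$, and satisfies $w(t)\ge|t|-\frac m2$ and $w(t)\ge\frac{t^2}{2m}-\frac m8$.
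\end{itemize}
\end{definition}

\begin{construction}\label{const:sweep}
The \emph{star} of a profile is the following plumbed configuration of spheres. Its \emph{center} $c$ has square $-e$, where $e\in\{1,2\}$ is the number of negative kinks. Each positive kink contributes an \emph{arm} consisting of one sphere $u$ of square $-m$. Each negative kink contributes an arm which is a chain $v_1,\dots,v_{m-1}$ of spheres of square $-2$. The spheres $u$ and $v_1$ meet $c$, and all intersections are positive.

For a kink $(\epsilon,t_0)$, let $\bar t\in\{0,\dots,m-1\}$ be the residue of $t-t_0$. A characteristic class $K$ on a manifold containing the star is \emph{in state $t$} if
\[
 K\cdot c=2w'(t)+e,\qquad K\cdot u=2\bar t-m,\qquad
 K\cdot v_j=\begin{cases}-2& j=m-\bar t,\\ 0&\text{otherwise.}\end{cases}
\]
We pass from state $t$ to state $t+1$ by the following \emph{moves}. First add $2c$. Then add $2u$ for each positive kink with $\bar t=m-1$. Finally, for each negative kink, add $2v_1,\dots,2v_{m-\bar t-1}$ in this order. The values on the arms are then those of state $t+1$. So is the value on $c$, because $2v_1$ is added for exactly those negative kinks with $t_0\not\equiv t+1$.

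Adding $2v$ changes $\iota$ by $\frac12(K\cdot v+v^2)$. This equals $w'(t)$ for the move along $c$. For a move along an arm we have $K\cdot v=-v^2$, and $\iota$ does not change.

The moves in one period add $2\Sigma$, where
\[
 \Sigma=mc+\sum u+\sum\sum_j(m-j)v_j .
\]
The class $\Sigma$ is orthogonal to the arms. The number $\Sigma\cdot c=\Sigma^2/m$ is the sum of the signs of the kinks, which is $0$ for $\pm$step and $\pm1$ for $\pm$well. For $K$ in state $0$ we have $K\cdot\Sigma=2w(m)-\Sigma^2=0$ in all four cases.
\end{construction}

\begin{lemma}\label{lem:closed}
For each of the four profiles $w$, there is a blow-up $X$ of $S^2\times S^2$ which is the union of regular neighborhoods $V$ and $V'$ of the stars of $w$ and $-w$, glued along their boundaries. It carries a characteristic class $K$ which is in state $0$ on both stars, vanishes on the fiber $\mathsf f$ of a ruling, and has $\iota(K)=0$.
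\end{lemma}
\begin{proof}
Take two disjoint horizontal sections $c$ and $c'$, and one fiber for each kink of $w$. Blow up the point where this fiber meets $c'$ if the kink is positive, and the point where it meets $c$ if the kink is negative. Then blow up $m-1$ more times, each time at the intersection of the proper transform of the fiber with the newest exceptional curve. In terms of the exceptional classes $E_1,\dots,E_m$, the fiber becomes the chain
\[
 u=\mathsf f-\textstyle\sum_j E_j,\qquad E_m,\qquad v_{m-1}=E_{m-1}-E_m,\quad\dots,\quad v_1=E_1-E_2 .
\]
Omitting the curves $E_m$ leaves the star of $w$ with center $c$ and the star of $-w$ with center $c'$. The $\CC^*$-action along the fibers lifts to $X$, and every orbit outside the stars runs from one star to the other. This gives the usual decomposition $X=V\cup V'$; compare~\cite{OW71}. We give all spheres of the second star the orientation opposite to the complex one.

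Define $K$ by $K\cdot\mathsf f=0$, by $K\cdot c=2w'(0)+e$, and, for a kink of sign $\epsilon$, by
\[
 K\cdot E_j=\epsilon\quad(j\le m-\bar t),\qquad K\cdot E_j=-\epsilon\quad(j>m-\bar t),
\]
where $\bar t$ is taken at $t=0$. This class is characteristic. It is a multiple of $\mathsf f$ plus a sum of all the classes $\pm E_j$, so $\iota(K)=0$. It has the required values on $c$ and on the arms of both stars.

Let $\Sigma$ and $\Sigma'$ be the classes attached to the two stars. Their sum is orthogonal to the arms and to each $E_m$, so it is a multiple of $\mathsf f$. Therefore $K\cdot\Sigma'=-K\cdot\Sigma=0$, and $K$ has the required value on $c'$ as well.
\end{proof}

\subsection{Two fillings}
Fix an arrangement. We use the parameter $x=(z,y)\in\RR^n\times\RR^r$, with coordinates $x_i$. To each coordinate we assign a profile $w_i$: the well for the coordinates of $z_+$, its negative for those of $z_-$, and $\epsilon_j$ times the step for $y_j$. Passing to the opposite arrangement replaces every $w_i$ by $-w_i$. Let $N$ be a common denominator of all coefficients of the $\ell_j$, and put
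\[
 \xi_j(x)=y_j-m\,\ell_j(z/m),\qquad C_{ji}=N\,\partial\xi_j/\partial x_i .
\]
The integers $C_{ji}$ do not depend on $m$.

\begin{proposition}\label{prop:W}
There is a compact simply connected $4$-manifold $W$ with a characteristic class $K_0$, containing disjoint stars of the profiles $w_i$ and disjoint spheres $\Lambda_1,\dots,\Lambda_r$ of square zero, with the following properties.
\begin{enumerate}
\item The $\Lambda_j$ miss the arms and meet the centers $c_i$ transversally, with $\Lambda_j\cdot c_i=C_{ji}$. A neighborhood of the union of all $c_i$ and $\Lambda_j$, which we call the \emph{core}, is independent of $m$.
\item $K_0$ is in state $0$ on each star, $K_0\cdot\Lambda_j=2N\xi_j(0)$, and $\iota(K_0)=0$.
\item The boundary $(Y,\fs)$ of $(W,K_0)$ is a rational homology sphere, and $b^+(W)=n_++r$.
\item There is a manifold $W'$ with the same properties for the opposite arrangement, whose boundary is $(-Y,\fs)$.
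\end{enumerate}
\end{proposition}
\begin{proof}
Apply Lemma~\ref{lem:closed} to $w_i$ to get $X_i=V_i\cup V_i'$. Over a small disk $\Delta$ of regular values, $X_i$ is $S^2\times\Delta$. We may assume that the decomposition cuts this piece along $S^1\times\Delta$. Form the connected sum $X$ of the $X_i$ at points of these solid tori. Then $X=V\cup V'$, where $V$ and $V'$ are the boundary connected sums of the $V_i$ and of the $V_i'$.

The halves of the pieces $S^2\times\Delta$ combine into $4$-balls $O\subset V$ and $O'\subset V'$, which are exchanged by a reflection fixing $O\cap O'$. The centers meet $O$ in standard disks, and $O\cap O'$ is the exterior in $\partial O$ of the unlink bounding them. In this exterior choose a link $\gamma_1,\dots,\gamma_r$ which is itself an unlink in $\partial O$ and has linking numbers $C_{ji}$ with the first unlink. It bounds disjoint disks $D_j\subset O$, and also their reflections $D_j'\subset O'$.

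Attach $2$-handles to $V$ and to $V'$ along the $\gamma_j$, with the framings given by these disks. We obtain simply connected manifolds $W$ and $W'$ with opposite boundaries. The disks close up to spheres $\Lambda_j$ and $\Lambda_j'$. The cycle $D_j-D_j'$ is homologous to $\sum_iC_{ji}\mathsf f_i$. With our orientations, (1) follows for both manifolds.

The union $W\cup W'$ is the result of surgery on $X$ along the $\gamma_j$. Its intersection form is that of $X$ plus $r$ hyperbolic planes, each spanned by $\Lambda_j$ and the corresponding belt sphere. Extend the classes of Lemma~\ref{lem:closed} by $0$ on the belt spheres and by the even number $2N\xi_j(0)$ on $\Lambda_j$. The extension has $\iota=0$, and its values on the stars are unchanged. It takes equal values on $\Lambda_j$ and $\Lambda_j'$, since it vanishes on the fibers. Its restrictions $K_0$ and $K_0'$ therefore satisfy the first two conditions of (2).

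The space $H_2(W;\Q)$ is the orthogonal sum of three subspaces. The first is spanned by the arms and is negative definite. The second is spanned by the $\Lambda_j$ and the classes $\Sigma_{y_j}$ of the step stars, and is a sum of $r$ hyperbolic planes. The third has the orthogonal basis $\Sigma_{z_i}+\sum_j(\partial\ell_j/\partial z_i)\Sigma_{y_j}$, with $n_+$ squares equal to $m$ and $n_-$ equal to $-m$. This proves (3) for $W$, and likewise for $W'$. It follows that $\iota(K_0)+\iota(K_0')=0$.

It remains to make both terms zero. For even $e$, cut $\#^e\overline{\mathbb{CP}}{}^2$ into a neighborhood of the sphere $E_1+\dots+E_e$ and its complement. Both pieces are simply connected and negative definite. A class $\sum\pm E_j$ with value $k\in\{0,2\}$ on this sphere has $\iota=\pm\frac18(1-k^2/e)$ on the two pieces. These numbers generate $\Q$. We may thus take boundary connected sums of $W$ with suitable pieces, and of $W'$ with the complementary pieces, to achieve $\iota(K_0)=\iota(K_0')=0$. The other properties are preserved.
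\end{proof}

By symmetry, we only consider $W$ from now on.

\subsection{Walls and indices}

\begin{notation}
For each coordinate $x_i$, we place the moves from state $t$ to state $t+1$ at points of $(t,t+1)$, called \emph{walls}. The move along the center is placed at $t+\frac14$, and the others are placed in order in $(t+\frac12,t+1)$. Around each wall $\omega$ choose closed intervals $J_\omega\subset\operatorname{int}J_\omega'$, with the $J_\omega'$ disjoint. We take $J_\omega'=[t+\frac18,t+\frac38]$ for the center, and $J'_\omega\subset(t+\frac12,t+1)$ otherwise. All choices are $m$-periodic. We call $\omega$ \emph{active} at $x$ if $x_i\in J_\omega$, and \emph{idle} otherwise. The spheres of the active walls belong to different stars, so they are disjoint.

The walls cut $\RR^{n+r}$ into chambers. Starting from $K(0)=K_0$, the moves define a characteristic class $K(x)$ on each chamber. On a wall we allow the class of any adjacent chamber. We also put
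\[
 \bar K(x)=K_0+\frac2m\sum_ix_i\Sigma_i,\qquad \Omega=\{x\mid |z_-|\le m/4\},\qquad \langle x\rangle=1+|z_+|/m .
\]

Let $v$ be a sphere of square $-e$ and let $k\equiv e \pmod 2$. Put $\kappa(k)=(k^2-k_0^2)/8e$, where $k_0\equiv k\pmod{2e}$ and $|k_0|\le e$. For a wall $\omega$ with sphere $v$, let $k_\omega^-$ and $k_\omega^+=k_\omega^--2e$ be the values of $K$ on $v$ just before and just after the wall. Set $\kappa_\omega(x)=\kappa(k_\omega^+)$ if $x$ lies before the wall, and $\kappa_\omega(x)=\kappa(k_\omega^-)$ if it lies after. The \emph{effective index} is
\[
 \nu(x)=\iota(K(x))-\sum_{\omega\text{ active}}\kappa_\omega(x).
\]
Crossing $\omega$ changes $\iota$ by $\kappa(k_\omega^-)-\kappa(k_\omega^+)$, so $\nu$ is well defined on the walls.
\end{notation}

\begin{lemma}\label{lem:nu}
Let $x\in\Omega$. Then $\nu(x)=\sum_i\nu_i(x_i)$, where
\begin{itemize}
\item $\nu_i(x_i)\ge\min\{w_i(\lfloor x_i\rfloor),w_i(\lceil x_i\rceil)\}$ for the coordinates of $y$;
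\item $\nu_i(x_i)=0$ for the coordinates of $z_-$;
\item $\nu_i(x_i)\ge\frac12\max\{0,|x_i|-\frac m2-1\}$ for the coordinates of $z_+$.
\end{itemize}
\end{lemma}
\begin{proof}
The stars are mutually orthogonal, so their contributions add. Let $x_i\in[t,t+1]$. Both values of $\kappa$ vanish for a move along an arm. Hence $\nu_i$ equals $w_i(t)$ or $w_i(t+1)$, unless the wall of the center is active. In that case $k_\omega^\pm=2w_i'(t)\mp e$, and
\[
 \nu_i=\min\{w_i(t),w_i(t+1)\}-\min\{\kappa(k_\omega^-),\kappa(k_\omega^+)\}.
\]
The last term vanishes when $|w_i'(t)|\le1$, which covers the first two cases. For the well it equals $j(j-1)/2$ with $j=|w_i'(t)|$, while the first term is at least $mj(j-1)/2$.
\end{proof}

Let $\cK(x)\subset H^2(W;\RR)$ be the union of the segments joining $\bar K(x)$ to the classes
\begin{equation}\label{eq:Ktilde}
 \tilde K=K(x)-\sum_{\omega\text{ active}}p_\omega\,\frac{K(x)\cdot v_\omega}{v_\omega^2}\,v_\omega,\qquad 0\le p_\omega\le1,
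\end{equation}
where $v_\omega$ is the sphere of $\omega$. In particular $K(x)\in\cK(x)$.

\begin{lemma}\label{lem:near}
There are a constant $C$ independent of $m$ and a constant $C_m$ such that, for $x\in\Omega$ and $K\in\cK(x)$,
\[
 |K\cdot c_i|\le C\langle x\rangle,\qquad |K\cdot\Lambda_j-2N\xi_j(x)|\le C\langle x\rangle,\qquad K^2\ge\frac{|z_+|^2}{m}-C_m .
\]
\end{lemma}
\begin{proof}
The first inequality holds for $\bar K(x)$ and for $\tilde K$ by Construction~\ref{const:sweep}. The difference $d=\tilde K-\bar K(x)$ is a combination of spheres of the stars. Its coefficients are at most $C\langle x\rangle$ on the centers and, by periodicity, at most $C_m$ on the arms. Since $\bar K(x)\cdot\Lambda_j=2N\xi_j(x)$, the second inequality follows.

Since the centers are disjoint and have negative square, the bound on the arm coefficients gives $d^2\le C_m$. Moreover,
\[
 \bar K(x)^2=K_0^2+\frac4m\Bigl(\sum z_{+,i}^2-\sum z_{-,i}^2\Bigr),\qquad \tilde K^2\ge K(x)^2=K_0^2+8\sum w_i(t_i)
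\]
for integers $t_i$ with $|t_i-x_i|\le1$. So the third inequality holds for these two classes. It holds on the segment between them because
\[
 \bigl((1-s)\bar K+s\tilde K\bigr)^2=(1-s)\bar K^2+s\tilde K^2-s(1-s)d^2. \qedhere
\]
\end{proof}

\section{The Bauer--Furuta map across walls}\label{sec:walls}

The construction involves a number $\epsilon>0$, the integer $m$, a length $T$, a compact box $Q\subset\Omega$ with integral vertices containing $0$, and a length $L$. They will be chosen in this order.

\subsection{The metrics}
For each sphere $v$ of a star, choose a thin closed tubular neighborhood $N_v$. Give it a metric of positive scalar curvature which is a product near the boundary, for example a connection metric with small torpedo fibers.

Let $\cS$ be the set of all $c_i$ and $\Lambda_j$. For each nonempty $I\subset\cS$, choose a regular neighborhood $U_I$ of the union of the spheres in $I$, and put $Z_I=\partial U_I$. We arrange that $U_I\subset\operatorname{int}U_{I'}$ for $I\subsetneq I'$, and that $N_{c_i}\subset\operatorname{int}U_I$ for $c_i\in I$. If $c_i\notin I$, we arrange that $U_I$ misses $N_v$ for all arm spheres $v$ of the $i$th star. The choices in the core are made independently of $m$.

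The group $H_2(U_I)$ has basis $I$. Whenever its intersection form is degenerate, fix a nonzero integral class $\Gamma_I$ in the kernel and a surface in $Z_I$ representing it. The centers span a negative definite subspace, so $\Gamma_I$ involves some $\Lambda_j$. Choose $R\ge2$ such that the absolute values of the coefficients of each $\Gamma_I$ sum to at most $R/2-1$. Put $\|\xi\|=\max_jR^{-j}|\xi_j|$.

Define continuous functions $\tau_v\colon\RR^{n+r}\to[0,1]$ for $v\in\cS$ as follows. The function $\tau_{c_i}$ is a fixed $1$-periodic function of $x_i$, equal to $1$ on $[\frac18,\frac38]$ and to $0$ on $[\frac12,1]$. For the other spheres, put
\[
 \tau_{\Lambda_j}=\max\Bigl\{0,\ \frac{2R^{-j}|\xi_j|}{\max\{1,\|\xi\|\}}-1\Bigr\}.
\]
Finally, with the convention $\max\varnothing=0$, put
\[
 \lambda_I=\max\Bigl\{0,\ \min_{v\in I}\tau_v-\max_{v\notin I}\tau_v\Bigr\}.
\]
At each point, the sets $I$ with $\lambda_I>0$ form a chain, and $\sum_I\lambda_I=\max_v\tau_v$. Each of these sets contains every $v$ with $\tau_v=1$ and no $v$ with $\tau_v=0$.

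\begin{construction}\label{const:metric}
Put $\lambda_0=1/(2\#\cS)$. Choose a continuous family of metrics $g^0_x$ on $W$, for $x\in\RR^{n+r}$, with the following properties.
\begin{enumerate}
\item It is a fixed product metric near $Y$.
\item If $\lambda_I(x)\ge\lambda_0$, it is a fixed product metric on a collar of $Z_I$.
\item If $x_i\in J_\omega'$, it is the chosen metric on $N_{v_\omega}$, and a product near $\partial N_{v_\omega}$.
\item The metrics lie in a compact set. For $\lambda_I(x)\ge\lambda_0$, their restrictions to $U_I$ and its collar lie in a compact set independent of $m$.
\end{enumerate}
Such a family exists. Indeed, the regions named in (1)--(3) are disjoint at each $x$, by the properties of $\lambda_I$ just listed. We first use a partition of unity to construct metrics on the core, parameterized by $\tau\in[0,1]^\cS$. We prescribe these on $U_I$ when $\lambda_I\ge\lambda_0$. We then extend them to $W$, again by a partition of unity, so that they depend only on $\tau(x)$ and on $x$ modulo $m$.

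The metric $g_x$ is obtained from $g_x^0$ by inserting cylinders. Along $Z_I$ we insert a \emph{shield} of length $T\max\{0,\lambda_I/\lambda_0-1\}$. Along $\partial N_{v_\omega}$ we insert a \emph{neck}, whose length varies continuously and periodically in $[0,4L]$, equals $4L$ near $J_\omega$, and vanishes outside $J_\omega'$.
\end{construction}

\subsection{The equations}
Let $\hat N_v=N_v\cup([0,\infty)\times\partial N_v)$, with coordinate $t$ on the end. When $\omega$ is active and $v=v_\omega$, the part $\{t\le4L\}$ of $\hat N_v$ is identified with a subset of $W$, which we call an \emph{active piece}.

Since $v^2<0$, the class of $v$ is represented on $\hat N_v$ by an exponentially decaying anti-self-dual harmonic form~\cite{APS}. Cutting off a primitive on the end, we obtain a Thom form $\theta_v$ supported in $\{t<L\}$. As $L\to\infty$, it stays bounded in $L^2$, and $\theta_v^+$ tends to zero in $L^2$ and in $L^\infty$. A \emph{model connection} is a spin$^c$ connection on $\hat N_v$ whose determinant curvature is a multiple of $\theta_v$, and which is pulled back from $\partial N_v$ on $\{t\ge L\}$.

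\begin{lemma}\label{lem:model}
Fix a spin$^c$ structure on $\hat N_v$ with $K\cdot v=k$. For large $L$, the Dirac operator $\hat D$ of a model connection is injective and Fredholm, and its cokernel has dimension $\kappa(k)$.
\end{lemma}
\begin{proof}
The scalar curvature is uniformly positive. Hence the operator on the end is invertible, and the Weitzenb\"ock formula gives injectivity. Let $v^2=-e$. The index is $\frac18(1-k^2/e)+\mathfrak n$, where $\mathfrak n$ is the correction term of the lens space $\partial N_v$ and depends only on $k$ modulo $2e$. In positive scalar curvature, $\mathfrak n$ is Fr{\o}yshov's invariant $h$, which equals $\frac18(k_0^2/e-1)$ by~\cite[\S2.3]{Fro10}. (This value follows by applying the Fr{\o}yshov inequality to the two pieces of $\#^e\overline{\mathbb{CP}}{}^2$ used in Proposition~\ref{prop:W}.)
\end{proof}

\begin{construction}[Reference connections]
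For each sphere $v$, fix a Hermitian line bundle with Chern class $v$, trivialized outside $N_v$. We realize each move by tensoring with this bundle. The spin$^c$ structures on the two sides of a wall are then identified outside $N_v$, compatibly with the walls of the other coordinates.

For each wall $\omega$ meeting $Q$, choose model connections $A_\omega^-$ and $A_\omega^+$ on the spin$^c$ structures before and after the wall, which agree on $\{t\ge L\}$. Then choose connections $A_x$ on $W$, continuous on each closed chamber of $Q$, with the following properties.
\begin{itemize}
\item Near $Y$, $A_x$ is a fixed translation-invariant connection with flat determinant.
\item On an active piece, $A_x$ is $A_\omega^-$ before the wall and $A_\omega^+$ after it.
\item The two connections given at a point of a wall agree outside its active piece.
\item The determinant curvatures $F_x$ are bounded in $L^2$, independently of $L$.
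\end{itemize}
These conditions are convex. They can be met near each point of $Q$, by taking the curvature to vanish on all necks apart from the prescribed multiples of $\theta_v$. Thus a partition of unity gives the family.
\end{construction}

\begin{construction}[The Fredholm maps]\label{const:f}
Let $x\in Q$. The unknowns are an imaginary $1$-form $a$ on $W$ whose restriction to $Y$ is coclosed, and a tuple $\Phi=(\phi,(\phi_\omega)_\omega)$ of positive spinors. The spinor $\phi$ lives on $(W,K(x))$. There is one \emph{auxiliary} spinor $\phi_\omega$ on a separate copy of $\hat N_{v_\omega}$ for each wall meeting $Q$. It is coupled to $A_\omega^+$ if $x$ lies before the wall, and to $A_\omega^-$ if $x$ lies after it. We use $L^2_5$ completions for the unknowns and $L^2_4$ completions for the target.

For each wall choose continuous functions $p_1,p_2,p_3$ of $x_i$ with values in $[0,1]$ and support in $J_\omega$. They equal $1$ at $\omega$, and $p_k=1$ on the support of $p_{k+1}$. Choose also cutoff functions $\psi_1,\psi_2,\psi_3$ on $\hat N_v$ with $|d\psi_k|\le2/L$, such that $\psi_k=1$ for $t\le(4-k)L+1$ and $\psi_k=0$ for $t\ge(5-k)L-1$. For $k=1,2$, let $\chi_k$ be the function on $W$ equal to $1-p_k\psi_k$ on the active pieces and to $1$ elsewhere.

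On the part $\{t\ge L\}$ of an active piece, $\phi$ and $\phi_\omega$ are sections of the same bundle. There we define $J(\phi,\phi_\omega)=(\phi_\omega,-\phi)$. Let $\mathbf D_x$ be the direct sum of $D_{A_x}$ and the auxiliary Dirac operators, plus the term
\[
 \pm\tfrac{\pi}{4}\,p_3\,\rho(d\psi_3)\,J
\]
for each active wall. The sign is $+$ before the wall and $-$ after it, and $\rho$ is Clifford multiplication. Put
\begin{equation}\label{eq:f}
 f_x(a,\Phi)=\Bigl(d^*a,\ \ \rho(d^+a)-\chi_1\bigl((\phi\phi^*)_0-\tfrac12\rho(F_x^+)\bigr),\ \ \mathbf D_x\Phi+\chi_2\,\rho(a)\phi\Bigr).
\end{equation}
Outside the active pieces, this is the Seiberg--Witten map for $A=A_x+a$.
\end{construction}

The auxiliary spinors store the interior of $N_v$ with the spin$^c$ structure that is not in use. At the wall, the two interiors are exchanged.

\begin{lemma}\label{lem:glue}
The maps~\eqref{eq:f} on the closed chambers glue to a continuous $\T$-equivariant map between Hilbert bundles over $Q$.
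\end{lemma}
\begin{proof}
For a wall $\omega$, consider the transformation $\exp(\frac\pi2\psi_3J)$ of the pair $(\phi,\phi_\omega)$. It is the identity for $t\ge2L$, and it is $(\phi,\phi_\omega)\mapsto(\phi_\omega,-\phi)$ near $t=L$. Hence it extends to an isomorphism $\mathsf R$ from the spinors before the wall to those after it, for both chiralities. Conjugation by $\mathsf R$ adds $\frac\pi2\rho(d\psi_3)J$ to the sum of the Dirac operators. So $\mathsf R$ intertwines the two operators $\mathbf D_x$ given at the wall.

At the wall, $\chi_1$ and $\chi_2$ vanish for $t\le2L$, so the remaining terms of~\eqref{eq:f} agree as well. The isomorphisms for different coordinates have disjoint supports and commute. Each is defined over the whole of $J_\omega$, so the glued bundles are locally trivial.
\end{proof}

\subsection{Some energy estimates}
A \emph{trajectory} over $x$ is a zero of $f_x$ together with a bounded half-trajectory of the Seiberg--Witten flow on $Y$ starting at its restriction. By Lemma~\ref{lem:model}, its idle auxiliary spinors vanish. We call it \emph{tame} if $\|a\|_{L^2}\le\sqrt L$ or $\Phi=0$. Write $F=F_x+2da$. We use the topological energy $\cE$ and its properties (E1)--(E3), which are recalled in Appendix~\ref{app:energy}.

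\begin{lemma}\label{lem:piece}
There is $s_0>0$ such that, if $L$ is large in terms of $Q$, every tame trajectory satisfies the following on every active piece $U$:
\[
 \cE(U)\ge\tfrac14\|F\|_{L^2(U)}^2+s_0\bigl(\|\phi\|_{L^2(U)}^2+\|\phi_\omega\|_{L^2}^2\bigr)-1 .
\]
\end{lemma}
\begin{proof}
In this proof $\Phi=(\phi|_U,\phi_\omega)$, and $o(1)$ refers to $L\to\infty$. The curvature equation reads
\[
 \tfrac12\rho(F^+)=\chi_1(\phi\phi^*)_0+\tfrac12(1-\chi_1)\rho(F_x^+),
\]
and $F_x^+|_U$ is $o(1)$ in $L^2$ and in $L^\infty$. Therefore
\begin{equation}\label{eq:curv}
 \tfrac14\int_UF\wedge F=\tfrac14\|F\|^2-\tfrac12\|F^+\|^2\ge\tfrac14\|F\|^2-\int_U\tfrac14\chi_1^2|\phi|^4-o(1)\bigl(1+\|\Phi\|^2\bigr).
\end{equation}

Let $A'=A_x+\chi_2a$. It agrees with $A$ near $\partial U$. Where $\chi_2\ne1$ we have $\chi_1=0$, and hence $d^+a=0$. Thus the self-dual determinant curvature of $A'$ is $F^++2(d\chi_2\wedge a)^+$. The Dirac equation gives $|(D_{A'}\phi,\hat D\phi_\omega)|\le CL^{-1}|\Phi|$. Add the Weitzenb\"ock formulas for $\phi$ on $U$ and for $\phi_\omega$ on $\hat N_v$. With $s$ the scalar curvature, we obtain
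\begin{equation}\label{eq:weitz}
 -\int_{\partial U}\langle\phi,D\phi\rangle\ge\|\nabla\Phi\|^2+\int\bigl(\tfrac s4-o(1)\bigr)|\Phi|^2+\int_U\tfrac12\chi_1|\phi|^4-\frac CL\|a\|_{L^2}\|\phi\|_{L^4(\mathrm{neck})}^2 .
\end{equation}
By the Kato and Sobolev inequalities on the cylinder, $\|\phi\|_{L^4(\mathrm{neck})}^2\le C(\|\nabla\Phi\|^2+\|\Phi\|^2)$, with $C$ independent of $L$. For a tame trajectory the last term of~\eqref{eq:weitz} is therefore absorbed by the first two. Since $s$ is uniformly positive and $0\le\chi_1\le1$, the sum of~\eqref{eq:curv} and~\eqref{eq:weitz} gives the claim.
\end{proof}

The next proposition confines the solutions near the affine subspace $\{\xi=0\}$. Its point is that the width of the confinement is controlled by the core alone.

\begin{proposition}[Vanishing]\label{prop:vanish}
Fix $\epsilon>0$. For every sufficiently large $m$, there are $T$ and $z_{\max}$ with the following property. Let
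\[
 \Omega_\infty=\{x\in\Omega\mid |\xi(x)|\ge\epsilon m\langle x\rangle\ \text{ or }\ |z_+|\ge z_{\max}\}.
\]
\begin{enumerate}
\item For any $Q$, and $L$ large in terms of $Q$, there is no tame trajectory over $Q\cap\Omega_\infty$.
\item For any $L$ and any $x\in\Omega_\infty$, every class in $\cK(x)$ has nonzero self-dual part for $g_x$.
\end{enumerate}
\end{proposition}
\begin{proof}
In this proof the constants $C$ are independent of $m,T,Q,L$, and the constants $C_m$ are independent of $T,Q,L$.

(1) Take a tame trajectory over $x$, and put $K=K(x)$. The functional $\cL$ decreases along the half-trajectory, and $\|\grad\cL\|\le1$ at some time. By (E1) and (E3),
\begin{equation}\label{eq:total}
 \cE(W)\le-\pi^2K^2+C_m .
\end{equation}
Divide $W$ into the active pieces, the other inserted cylinders, and the remainder. By Lemma~\ref{lem:piece} and (E2), the energy is at least $-1$ on each active piece, at least $0$ on each cylinder, and at least $-\frac1{16}\int s^2\ge-C_m$ on the remainder. Hence $K^2\le C_m$. By Lemma~\ref{lem:near}, this bounds $|z_+|$, and we choose $z_{\max}$ larger than the bound.

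The same lemma gives $K^2\ge-C_m$. So the energy of each shield is at most some $C_m$, and we choose $T$ larger than this constant.

Suppose that $\|\xi(x)\|\ge1$. Then some $\tau_{\Lambda_j}$ equals $1$, so some $I$ has $\lambda_I\ge2\lambda_0$. This $I$ contains at least one $\Lambda_j$, and
\begin{equation}\label{eq:lacunary}
 \tfrac12R^j\|\xi\|\le|\xi_j|\le R^j\|\xi\|\qquad\text{for all }\Lambda_j\in I .
\end{equation}
Its shield has length at least $T$. By (E2), it contains a slice on which $\|\grad\cL\|\le1$. The bounds of (E3) on this slice depend only on the metric of $Z_I$. We claim that $\|\xi\|\le C\langle x\rangle$.

Suppose first that the form of $U_I$ is degenerate. Integrating $F$ over the surface representing $\Gamma_I$ gives $|K\cdot\Gamma_I|\le C$, since this number is the integral of $F$ against a fixed closed $1$-form on the slice. On the other hand, consider the largest $j$ such that $\Lambda_j$ occurs in $\Gamma_I$. By~\eqref{eq:lacunary}, Lemma~\ref{lem:near} and the choice of $R$, its term dominates, and $|K\cdot\Gamma_I|\ge2N\|\xi\|-C\langle x\rangle$. The claim follows.

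Suppose next that the form is nondegenerate. Let $U$ be the part of $W$ inside the slice. The lower bounds above, with Construction~\ref{const:metric}(4), give $\cE(U)\ge-C$. By (E1) and (E3), we get $(K|_{U_I})^2\le C$. Now the classes
\[
 \hat\Lambda_j=\Lambda_j+\sum_{c_i\in I}\frac{C_{ji}}{|c_i^2|}\,c_i\qquad(\Lambda_j\in I)
\]
span the orthogonal complement of the centers in $H_2(U_I;\RR)$. Their Gram matrix has entries $\sum_{c_i\in I}C_{ji}C_{j'i}/|c_i^2|$. It is positive semidefinite and nondegenerate, hence positive definite. Since $|K\cdot c_i|\le C\langle x\rangle$, we conclude that $|K\cdot\hat\Lambda_j|\le C\langle x\rangle$. The claim follows from~\eqref{eq:lacunary} and Lemma~\ref{lem:near}.

In all cases $|\xi(x)|\le C\langle x\rangle$. This proves (1) as soon as $\epsilon m>C$.

(2) Suppose that $K\in\cK(x)$ has zero self-dual part. Then it is represented by $\frac i{2\pi}F$, where $F$ is an anti-self-dual $L^2$ harmonic form on $W\cup([0,\infty)\times Y)$. Put $\cE(U)=\frac14\int_UF\wedge F=\frac14\|F\|^2_{L^2(U)}$. The total energy is $-\pi^2K^2$. We repeat the proof of (1) with $\Phi=0$ and with a slice on which $F$ is bounded in $L^2$. The energy of every region is now nonnegative, and integrality of $K$ is not needed.
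\end{proof}

\begin{proposition}[Boundedness]\label{prop:bounded}
Fix $m$, $T$ and $Q$. For large $L$, every tame trajectory satisfies $\|a\|_{L^2}<\sqrt L$. For such an $L$, the tame trajectories are uniformly bounded in every Sobolev norm.
\end{proposition}
\begin{proof}
Use Lemma~\ref{lem:piece} on the active pieces and (E2) elsewhere. All necks have positive scalar curvature, and the rest of $W$ has geometry independent of $L$. Thus~\eqref{eq:total} bounds $\|F\|_{L^2(W)}$ and $\|\Phi\|_{L^2}$ independently of $L$. The same is then true of $\|da\|_{L^2}$ and, by Lemma~\ref{lem:gauge}, of $\|a\|_{L^2}$. This proves the first statement.

Now fix $L$. Since $\cE(W)$ is bounded below, $\cL$ is bounded above at the start of the half-trajectory. The half-trajectory therefore has bounded energy. After a gauge transformation it extends the solution over $[0,\infty)\times Y$, as in~\cite[\S4.1]{Kha15}. By (E2), we have uniform local $L^2$ bounds for $F$ and $\Phi$ everywhere.

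In the interior of $\{\chi_1=0\}$ we have $d^*a=d^+a=0$. Hence $a$ is bounded with all derivatives on compact subsets, and so is $\Phi$, which solves a linear elliptic equation. Near every other point, the equations for $(A,\phi)$ are gauge invariant and include $D_A\phi=0$. Since $\chi_1\ge0$, the Weitzenb\"ock formula gives $d^*d|\phi|^2\le C|\phi|^2$ there. So $\phi$ and $F^+$ are bounded pointwise. Elliptic bootstrapping in local Coulomb gauges then bounds all derivatives of $F$ and all covariant derivatives of $\phi$.

Since $b_1(W)=b_1(Y)=0$, these bounds give Sobolev bounds in the gauge slices of $W$ and $Y$. The auxiliary spinors are bounded by Lemma~\ref{lem:model}, because $\hat D\phi_\omega$ is bounded and has fixed compact support.
\end{proof}

\subsection{The map associated with a cycle}

\begin{proof}[Proof of Theorem~\ref{thm:cycles}]
We construct the map for $\zeta$ using $W$. The map for $\zeta'$ is constructed in the same way using $W'$, with $m$ large enough for both.

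\emph{The parameter space.} The image of $\zeta$ and its rays meet $[-1,1]^n$ in a compact set. Choose $\epsilon<\frac1{16}$ so that the required inequalities $\mu\ge0$ and $\mu\ge1$ persist on this set when each value $\ell_j(z)$ is changed by at most $3\epsilon$. Choose $m\ge\max\{1/\epsilon,\,4r+8\}$ as in Proposition~\ref{prop:vanish}, and then $T$ and $z_{\max}$.

Attach a collar $\partial B\times[1,t_1]$ to $B$ and extend $\zeta$ along the rays, with $t_1$ so large that $m|\zeta_+|\ge z_{\max}$ at the far end. We keep the names $B$, $\partial B$ and $B_1$, with the collar included in $B_1$. Put $\tilde B=B\times[-1,1]^r$, and define $x\colon\t\tilde B\to\Omega$ by
\[
 z(b,u)=m\zeta(b),\qquad \xi(b,u)=\epsilon m\bigl(1+|\zeta_+(b)|\bigr)u .
\]
It maps $\partial\tilde B=(\partial B\times[-1,1]^r)\cup(B\times\partial[-1,1]^r)$ into $\Omega_\infty$. We claim that
\begin{equation}\label{eq:nu}
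 \nu\ge0\ \text{ on }\tilde B,\qquad \nu\ge1\ \text{ on }\tilde B_1=B_1\times[-1,1]^r .
\end{equation}
If $|\zeta(b)|\le1$, each integer $t$ within distance $1$ of $y_j$ satisfies $|t/m-\ell_j(\zeta(b))|\le3\epsilon$. Hence $|t|<m/2$, and the step takes the value $1$ at $t$ exactly when $t>0$. The claim then follows from Lemma~\ref{lem:nu} and the choice of $\epsilon$. If $|\zeta(b)|>1$, the same lemma gives $\nu\ge\frac12(\frac m2-1)-r\ge1$.

Choose $Q$ containing $x(\tilde B)$, and then choose $L$ large.

\emph{Correcting the index.} Let $\mathfrak n$ be the correction term of $(Y,\fs)$ and its metric. By Lemma~\ref{lem:model}, the operator $\mathbf D_x$ with the spectral boundary condition has index $\mathfrak n-d$, where
\[
 d=\sum_{\text{all }\omega}\kappa_\omega(x)-\iota(K(x)).
\]
This integer is independent of $x$, and its value at $x=0$ is nonnegative.

For each wall and each of its two sides, choose a basis of a complement to the image of the auxiliary Dirac operator used on that side. Multiply this basis by a continuous function on $Q$ which is nonzero exactly where $x$ is on that side and $\omega$ is idle. Enumerate the resulting sections of the target bundle as $e_1,e_2,\dots$. At $x$, exactly $d+\nu(x)$ of them are nonzero, and these are linearly independent. Put
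\[
 \sigma_l=\sum_kk^le_k\qquad(0\le l\le d).
\]
By the Vandermonde determinant and~\eqref{eq:nu}, the sections $\sigma_0,\dots,\sigma_{d-1}$ are independent over $\tilde B$, and $\sigma_0,\dots,\sigma_d$ are independent over $\tilde B_1$.

Let $\mathbb D\subset\CC$ be the unit disk, with the standard $\T$-action. Over the base $\tilde B\times\mathbb D$, consider the family of maps
\[
 (a,\Phi,\eta_0,\dots,\eta_{d-1})\longmapsto f_x(a,\Phi)-\sum_{l=0}^{d}\eta_l\sigma_l(x),
\]
where $\eta_0,\dots,\eta_{d-1}\in\CC$ are new unknowns and $\eta_d\in\mathbb D$ is a parameter. The new term lies in the idle summands. There the equations are linear and decoupled, and the new term lies in a complement to the image. So the zeros are the solutions of the two separate equations $f_x(a,\Phi)=0$ and $\sum\eta_l\sigma_l(x)=0$. In particular the $\eta_l$ are bounded on the zero set, and there is no zero over $\tilde B_1\times\partial\mathbb D$.

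The linear part is pulled back from the contractible box $Q$. Its index bundle is therefore trivial, equal to $\mathfrak n\CC-\RR^{n_++r}$. By Propositions~\ref{prop:vanish} and~\ref{prop:bounded}, Lemma~\ref{lem:conley} applies with the seminorm $\|a\|_{L^2}/\sqrt L$. It gives a $\T$-map
\[
 (\tilde B\times\mathbb D)\big/\bigl((\partial\tilde B\times\mathbb D)\cup(\tilde B_1\times\partial\mathbb D)\bigr)\longrightarrow\Sigma^{n_++r}\SWF(Y,\fs),
\]
where $\tilde B_1$ is omitted if no heavy subcomplex is given. Restricting to $\eta_d=0$ and desuspending $r$ times gives the required map from $B/\partial B$. Moving $\eta_d$ from $0$ to $1$ is a non-equivariant homotopy to a map that factors through $B/B_1$.

\emph{The fixed points.} On fixed points, the family is $a\mapsto(d^*a,\,d^+a+\frac12(\chi_1F_x)^+)$. The form $\chi_1F_x$ is closed, because $F_x$ vanishes where $d\chi_1\ne0$. It represents a constant multiple of a class $\tilde K(x)$ of the form~\eqref{eq:Ktilde}, which is continuous in $x$. By Lemma~\ref{lem:conley}, the map on fixed points is given by the section $\tilde K(x)^+$ of the bundle $H^+_{g_x}$. It thus suffices to show that this section is homotopic on $\partial\tilde B$ to $(z_+,\xi)$, through nowhere vanishing sections.

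Let $\Pi\subset H^2(W;\RR)$ be spanned by the classes $\Sigma_i$ for the coordinates of $z_+$ and $y$. It has dimension $b^+(W)$, and the intersection form is nonnegative on it. Hence $\Pi\to H^+_g$ is an isomorphism for every metric $g$, and we use it to trivialize the bundle. The metrics $g_x$ lie in a compact set, so in this trivialization
\[
 \bar K(x)^+=\tfrac2m(z_+,y)+O(1)\qquad(x\in\Omega).
\]
First deform $\tilde K(x)$ linearly to $\bar K(x)$. Then multiply the coordinates $(z_+,\xi)$ of $x$ by a factor growing from $1$, keeping $z_-$ fixed. This preserves $\Omega_\infty$, so by Proposition~\ref{prop:vanish}(2) the self-dual part never vanishes. Once the factor is large, we may discard the bounded term. Finally, $y-\xi$ is a linear function of $z_+$ plus a bounded term, so $(z_+,y)$ is homotopic to $(z_+,\xi)$.

The map on fixed points is therefore $\pm\deg\zeta$. Changing its sign if necessary completes the proof.
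\end{proof}

\appendix
\section{Recollection: the relative Bauer--Furuta construction}

\subsection{Energy}\label{app:energy}
Let $(A,\phi)$ be a configuration on a compact spin$^c$ $4$-manifold $U$ with a product metric near the boundary, and let $F$ be its determinant curvature. Its topological energy is
\[
 \cE(U)=\frac14\int_UF\wedge F-\int_{\partial U}\langle\phi,D\phi\rangle,
\]
where $D$ is the boundary Dirac operator. Let $\cL$ be the Chern--Simons--Dirac functional, based at a connection with flat determinant when the spin$^c$ structure is torsion.
\begin{enumerate}
\item[(E1)] The energy is additive under cutting along product hypersurfaces. If the form of $U$ is nondegenerate, then $\cE(U)=-\pi^2K^2-2\cL(\partial U)$.
\item[(E2)] For a solution of the Seiberg--Witten equations,
\[
 \cE(U)=\int_U\tfrac14|F|^2+|\nabla_A\phi|^2+\tfrac14\bigl(|\phi|^4+s|\phi|^2\bigr).
\]
On a cylinder, we also have $\cE\ge\int\|\grad\cL\|^2\,dt$.
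\item[(E3)] Suppose that $\|\grad\cL\|\le1$ for a configuration on a closed $3$-manifold. Then $\|F\|_{L^2}$ and $\|\phi\|_{L^2}$ are bounded in terms of the metric alone. If the spin$^c$ structure is torsion, so is $|\cL|$.
\end{enumerate}
For (E1) and (E2), see~\cite[\S4.5]{KM07}. For (E3), apply the Weitzenb\"ock formula to the translation-invariant configuration on a unit cylinder. It bounds the integral in (E2) by a multiple of $\|\grad\cL\|^2$. In the torsion case $F$ is exact, and Hodge theory gives $|\cL|\le C\|F\|^2+\|\phi\|\,\|D\phi\|$.

\subsection{Finite-dimensional approximation}
Let $\mathcal V$ be the $L^2_{9/2}$ Coulomb slice of $(Y,\fs)$, and let $\Pi^-$ be the nonpositive spectral projection of the linear part of its flow. Recall that the correction term $\mathfrak n$ is the index of the Dirac operator of a filling minus $\iota$. The Conley index of the approximate flow, desuspended by the nonpositive eigenspaces, is $\Sigma^{\mathfrak n\CC}\SWF(Y,\fs)$.

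The following is the construction of~\cite[\S9]{Man03} and~\cite[\S4]{Kha15}, with parameters as in~\cite[\S2.3]{KT22}. We state it in terms of the properties of the $4$-dimensional map that it uses.

\begin{lemma}\label{lem:conley}
Let $(B,B_0)$ be a finite semifree $\T$-CW pair. Let $f=l+c\colon\mathcal H'\to\mathcal H$ be a continuous $\T$-map of Hilbert bundles over $B$, with $l$ linear and $c$ compact, and let $\res\colon\mathcal H'\to\mathcal V$ be fiberwise linear and equivariant. Suppose that $(l,\Pi^-\res)$ is Fredholm, with constant index bundle $\mathrm{ind}$. Let $q$ be a continuous invariant fiberwise seminorm on $\mathcal H'$.

Assume that the trajectories with $q\le1$ are uniformly bounded, satisfy $q<1$, and do not lie over $B_0$. Then $f$ defines a $\T$-map
\[
 (B/B_0)\wedge S^{\mathrm{ind}}\longrightarrow\Sigma^{\mathfrak n\CC}\SWF(Y,\fs).
\]
Assume further that on fixed points $f$ is affine, $(l,\Pi^-\res)$ is injective, and all trajectories satisfy $q\le1$. Then the map on fixed points is the one defined by the section $(f(0),0)$ of the cokernel bundle of $(l,\Pi^-\res)$.
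\end{lemma}
\begin{proof}
Let $\mathcal D\subset\mathcal H'$ be the intersection of $\{q\le1\}$ with a ball bundle whose radius exceeds the bound on trajectories. Choose a ball $\mathcal B\subset\mathcal V$ which isolates the flow, and whose interior contains $\res(\mathcal D)$ and all the half-trajectories in question. Take increasing finite-dimensional approximations of $f$ and of the flow as in~\cite{Kha15}. The fibers of $\mathcal D$ meet the approximating subspaces in convex bodies.

Let $K_1$ be the set of projected restrictions of the approximate zeros in $\mathcal D$. Let $K_2\subset K_1$ come from those on the fiberwise boundary of $\mathcal D$ or over $B_0$. Consider a sequence of approximate zeros, with errors tending to zero, whose approximate half-trajectories stay in $\mathcal B$. By~\cite[\S4]{Kha15}, a subsequence of these half-trajectories converges to a half-trajectory, and the $\Pi^-$-components of their initial points converge strongly. This statement concerns only the flow on $Y$. The compactness of $c$ and of $B$, together with the Fredholm estimate for $(l,\Pi^-\res)$, then makes a subsequence of the approximate zeros converge strongly.

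The limit is a trajectory with $q\le1$. It follows that, for a sufficiently good approximation, no forward orbit from $K_2$ stays in $\mathcal B$, and a forward orbit from $K_1$ that stays in $\mathcal B$ avoids $\partial\mathcal B$. By~\cite[Theorem~4]{Man03}, there is an equivariant index pair containing $(K_1,K_2)$. The approximations of $f$ and $\res$ now define the map.

On fixed points the flow is linear, and its Conley index is identified with a sphere by $\Pi^-$. The map is then the collapse map of a family of injective affine maps, all of whose zeros are interior to $\mathcal D$. This is a suspension of the map given by the cokernel section.
\end{proof}

For~\eqref{eq:f}, the Fredholm property follows from~\cite[\S3]{Kha15} and Lemma~\ref{lem:model}, and the remaining terms are compact. The operator on $1$-forms is injective. Its cokernel is the space $H_g^+$ of self-dual $L^2$ harmonic forms on $W\cup([0,\infty)\times Y)$, which is a maximal positive subspace of $H^2(W;\RR)$~\cite{APS}.

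\subsection{A uniform gauge estimate}

\begin{lemma}\label{lem:gauge}
Fix $m$ and $T$. There is a constant $C$, independent of $x$ and $L$, such that $\|a\|_{L^2}\le C\|da\|_{L^2}$ for every coclosed $1$-form $a$ on $(W,g_x)$ with coclosed restriction to $Y$.
\end{lemma}
\begin{proof}
Cut the long necks into overlapping cylinders of bounded length. Together with the $N_v$ behind them and the rest of $W$, these give a cover whose nerve is a tree. The pieces and their overlaps are connected, have $H^1(-;\RR)=0$, and have metrics in a compact set independent of $L$.

On each piece, choose a function $h_k$ with $\|a-dh_k\|_{L^2_1}\le C\|da\|_{L^2}$ there. Since the nerve is a tree, we can add constants so that the differences of the $h_k$ have mean zero on the overlaps. By the Poincar\'e inequality, a partition of unity then gives $a=a'+dh$ with $\|a'\|_{L^2_1}\le C\|da\|_{L^2}$ on $W$.

Since $a|_Y$ is coclosed, we have $\|dh|_Y\|_{L^2}\le\|a'|_Y\|_{L^2}$. Normalize $h|_Y$ to have mean zero, and extend it to a function $\tilde h$ supported in the collar of $Y$ with $\|d\tilde h\|_{L^2}\le C\|da\|_{L^2}$. The coclosed form $a$ is orthogonal to $d(h-\tilde h)$. Therefore $\|a\|_{L^2}\le\|a'+d\tilde h\|_{L^2}\le C\|da\|_{L^2}$.
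\end{proof}

\end{document}
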